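\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemme}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remarka}{Remark}

\title{Self-similar pinch-off for the three-dimensional free boundary Navier-Stokes equations: existence of an Eggers profile and breakup of a liquid jet}
\author{Claude}
\date{Autonomous unpublished manuscript}
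\begin{document}
\maketitle

\begin{abstract}
We consider the incompressible Navier-Stokes equations with surface tension for a periodic liquid jet in three dimensions. We construct smooth axisymmetric solutions, without external force, whose radius vanishes at one point at a finite time $T$. The minimal radius behaves like $T-t$ and the velocity like $(T-t)^{-1/2}$, as Eggers predicted in 1993. We first prove the existence of an analytic solution of his similarity equations, which had only been solved numerically. They come from a one-dimensional compressible Navier-Stokes system with negative pressure. We solve them by shooting between two resonances of the equation for the effective velocity. We then perturb the profile into an exact three-dimensional solution. No step is computer assisted.
\end{abstract}

\section{Introduction}
This paper deals with the breakup of a viscous liquid jet under the action of surface tension. The liquid fills
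$$\Omega(t)=\{(z,x_\perp)\in(\R/L\mathbb Z)\times\R^2,\;|x_\perp|<h(t,z)\},$$
and its velocity $\bu$ and pressure $p$ satisfy:
\begin{equation}
\begin{cases}
\p_t\bu+\bu\cdot\nabla\bu-\nu\Delta\bu+\nabla p=0,\quad{\rm div}\,\bu=0&\mbox{in }\Omega(t),\\
(2\nu\DD\bu-pI)\mathbf n=-\varkappa\mathbf n&\mbox{on }\Gamma(t)=\p\Omega(t),\\
\p_th=(1+h_z^2)^{1/2}\,\bu\cdot\mathbf n&\mbox{on }\Gamma(t).
\end{cases}
\label{NS}
\end{equation}
Here $\DD\bu$ is the symmetric gradient, $\mathbf n$ is the outer normal and
$$\varkappa=h^{-1}(1+h_z^2)^{-1/2}-h_{zz}(1+h_z^2)^{-3/2}.$$
By a choice of units, the density and the surface tension are equal to $1$ and $\nu=\frac13$.

For a slender jet with axial velocity $u(t,z)$, a formal expansion of (\ref{NS}) gives (see Eggers and Dupont \cite{ED}):
\begin{equation}
h_t+uh_z=-\frac12hu_z,\qquad u_t+uu_z=\frac{h_z}{h^2}+\frac{(h^2u_z)_z}{h^2}.
\label{jet}
\end{equation}
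Eggers \cite{E93,E95} predicted that solutions of (\ref{NS}) pinch off along a self-similar solution of (\ref{jet}), in which inertia, viscosity and surface tension balance. He computed this solution numerically, and asked in \cite{E95} for an analytical theory of its selection. Brenner, Lister and Stone \cite{BLS} then found a countable family of profiles. The computations of Dallaston et al.\ \cite{DZSE} indicate that the first one is linearly stable.

Much less has been proved. Breakup in the one-dimensional model without inertia was studied by Renardy \cite{Re} and Papageorgiou \cite{Pa}. With inertia, Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP} showed that a periodic solution of (\ref{jet}) remains smooth as long as $h$ is bounded below. For the free boundary Navier-Stokes equations, splash singularities were constructed by Castro et al.\ \cite{CCFGG} and by Coutand and Shkoller \cite{CS}, and with surface tension by Giga and Gu \cite{GG}. In a splash two parts of the surface meet from the outside, whereas in a pinch-off the liquid itself is squeezed to a point. To our knowledge, neither the existence of the profile nor the pinch-off of a liquid jet governed by (\ref{NS}) has been established. We prove both.

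Our starting point is an idea of Haspot \cite{Ha} on one-dimensional compressible flow. The effective velocity $v=u+\mu(\rho)\rho_z/\rho^2$, which underlies the Bresch-Desjardins entropy \cite{BD}, satisfies a damped transport equation. It gains no regularity while $u$ does, and the density gradient is proportional to $v-u$. The regularity of the density is therefore decided by that of $v$. As noted in \cite{CDNP}, (\ref{jet}) is a compressible system with $\rho=h^2$, $\mu(\rho)=\rho$ and pressure $-\sqrt\rho$. Its second equation is equivalent to:
\begin{equation}
v_t+uv_z=\frac{v-u}{2h},\qquad v=u+\frac{2h_z}{h}.
\label{eff}
\end{equation}
The damping has become an amplification. For a self-similar solution it competes with the stretching of the neck, and $v$ has in general a singular component $|\xi-\xi_0|^\kappa$ at the stagnation point $\xi_0$. The radius is smooth when this component is absent. We find such a profile between the resonances $\kappa=1$ and $\kappa=2$.

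The shooting parameters and the resonances come from the numerical works \cite{E95,BLS}. Shooting near resonances, and then correcting finitely many unstable modes, is also the strategy of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for compressible implosion. To pass to (\ref{NS}) we use a divergence preserving change of unknown in the spirit of Beale \cite{Be}, the good unknown of Alinhac \cite{Al} and a Nash-Moser scheme (see \cite{SR}).

\section{Main result}
We place the singularity at $(t,z)=(0,0)$ and write $s=-t$.
\begin{definition}
A profile is a pair $(H,U)$ of smooth functions on $\R$, with $H>0$, such that
$$h=sH(\xi),\qquad u=s^{-1/2}U(\xi),\qquad\xi=s^{-1/2}z,$$
solves (\ref{jet}), and such that $\xi^{-2}H\to a_\pm\in(0,\infty)$ and $\xi U\to b_\pm\in\R$ as $\xi\to\pm\infty$.
\end{definition}
\begin{theorem}
\label{theo1}
There exists a real analytic profile. For every $j\geq0$ it satisfies:
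\begin{equation}
|H^{(j)}(\xi)|\leq C_j(1+|\xi|)^{2-j},\qquad|U^{(j)}(\xi)|\leq C_j(1+|\xi|)^{-1-j}.
\label{symb}
\end{equation}
The function $U+\xi/2$ has a single zero $\xi_0$, with $-19<\xi_0<0$ and $\frac1{11}<H(\xi_0)<\frac16$. In particular the profile is not symmetric.
\end{theorem}
\begin{theorem}
\label{theo2}
Let $(H,U)$ be any profile satisfying (\ref{symb}). There exists $\theta\in(0,\frac12)$ such that the following holds for every sufficiently small period $L$. For some $T>0$, the system (\ref{NS}) has an axisymmetric solution without swirl on $[-T,0)$, which is $C^\infty$ up to the boundary and satisfies:
\begin{equation}
C^{-1}(s+z^2)\leq h(t,z)\leq C(s+z^2)\qquad\mbox{for }|z|\leq L/2.
\label{main1}
\end{equation}
Moreover, for every $R>0$, small $s$ and $|\xi|\leq R$, uniformly on the cross section:
\begin{equation}
|s^{-1}h(t,s^{1/2}\xi)-H(\xi)|+|s^{1/2}\bu(t,s^{1/2}\xi,x_\perp)-U(\xi)\mathbf e_z|\leq C_Rs^\theta.
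\label{main2}
\end{equation}
\end{theorem}
\begin{remarka}
Together, the two theorems give smooth initial data for which the jet breaks at a single point in finite time and the velocity becomes unbounded.
\end{remarka}
\begin{remarka}
In the units of \cite{E93} the radius is $H/3$, so our bounds read $\frac1{33}<H(\xi_0)/3<\frac1{18}$. The value $0.0304\ldots$ computed by Eggers lies in this interval. We prove neither uniqueness of the profile in this range nor stability of the pinch-off.
\end{remarka}
We recall the Poincar\'e-Miranda theorem in the form that we need.
\begin{lemme}
\label{PM}
Let the boundary of a rectangle be the union of four consecutive closed arcs, contained in this order in relatively open sets $R_+,L_-,R_-,L_+$. If $R_+\cap R_-=L_+\cap L_-=\emptyset$, some interior point belongs to none of the four sets.
\end{lemme}
Indeed it suffices to take a common zero of ${\rm dist}(\cdot,R_+^c)-{\rm dist}(\cdot,R_-^c)$ and ${\rm dist}(\cdot,L_+^c)-{\rm dist}(\cdot,L_-^c)$.

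Theorem \ref{theo1} is proved in Section \ref{sec3} and Theorem \ref{theo2} in Section \ref{sec4}. Auxiliary notation is local to each section.

\section{Proof of Theorem \ref{theo1}}
\label{sec3}
Write $v=s^{-1/2}V(\xi)$ and set:
$$P=V-U=2H'/H,\qquad K=1/H,\qquad W=U+\xi/2,\qquad Q=WP.$$
The mass equation reads $U'=2-Q$, and (\ref{eff}) reads $WV'+V/2=KP/2$. Thus:
\begin{equation}
W'=\frac52-WP,\qquad K'=-\frac{KP}2,\qquad WP'=P\Big(W^2+\frac{K-1}2\Big)-\frac{10W-\xi}4.
\label{ode}
\end{equation}

\subsubsection*{Solutions near the stagnation point}
Let $W(\xi_0)=0$, so that $\xi_0=-2U_0$ with $U_0=U(\xi_0)$. Write $K(\xi_0)=K_0=1+5\kappa$ and $P=\sum P_j(\xi-\xi_0)^j$. The last equation forces $P_0=U_0/(5\kappa)$.

To treat large values of $P_1,P_2$ we rescale by $\xi-\xi_0=\lambda r$, $W=\lambda w$, $P=p/\lambda$ and $p_j=\lambda^{j+1}P_j$:
\begin{equation}
w'=\frac52-wp,\quad K'=-\frac{Kp}2,\quad wp'=\frac{K-1}2p-\frac{5\kappa}2p_0+\lambda^2\Big(pw^2-\frac{10w-r}4\Big).
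\label{odel}
\end{equation}
We have $w=\frac52r-\frac54p_0r^2+\cdots$ and $K/K_0=1-\frac12p_0r+(\frac18p_0^2-\frac14p_1)r^2+\cdots$. The terms of order one and two in the last equation give:
\begin{equation}
\begin{aligned}
10(\kappa-1)p_1&=24\lambda^2+K_0p_0^2,\\
40(2-\kappa)p_2&=p_0\big[150\lambda^2+K_0p_0^2-(6K_0-20)p_1\big].
\end{aligned}
\label{comp}
\end{equation}
\begin{lemme}
\label{loc}
Let $(\lambda,\kappa,p_0,p_1,p_2)$ range in a compact subset of $[0,1]\times[1,2]\times\R^3$ on which (\ref{comp}) holds. On a fixed disc $|r|<r_0$, the system (\ref{odel}) has a unique holomorphic solution with $w(0)=0$, $K(0)=K_0$ and $p=p_0+p_1r+p_2r^2+O(r^3)$. It depends continuously on the parameters.
\end{lemme}
\pf Write $p=p_0+p_1r+p_2r^2+r^3R$. The first two equations give $K=K_0\exp(-\frac12\int_0^rp)$ and $w=\frac52K^2\int_0^rK^{-2}$. Hence $R$ modifies $K$ and $w/r$ by $O(r^4\|R\|_\infty)$. We multiply the third equation by $r^{-2}/w$ and use (\ref{comp}):
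$$rR'+(3-\kappa)R=G_0(r)+rG_1[R](r).$$
Here $G_0$ is holomorphic, and $G_1$ is Lipschitz on bounded sets of holomorphic functions, uniformly for small $r_0$. The inverse of the left hand side is $G\mapsto\int_0^1\tau^{2-\kappa}G(\tau r)d\tau$, which has norm at most $1$. The contraction principle applies for $r_0$ small.\fin

We call \emph{right branch} the maximal continuation of this solution to $\xi>\xi_0$ with $W>0$. The system (\ref{ode}) is invariant under $(\xi,W,P)\mapsto-(\xi,W,P)$. The \emph{left branch} is thus the right branch for the data $(\kappa,-P_0,P_1,-P_2)$, and it suffices to study right branches.

Set $M=\int_{\xi_0}^\xi H^2$ and $\bar U=M^{-1}\int_{\xi_0}^\xi H^2U$. The equations (\ref{jet}) read $(H^2W)'=\frac52H^2$ and $(H^2WU-H-H^2U')'=2H^2U$. Integrating from $\xi_0$ gives:
\begin{equation}
W=\frac52MK^2,\qquad Q=2+K-cK^2-WG,\qquad G=U-\frac45\bar U,\quad c=\frac{2+K_0}{K_0^2}.
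\label{mom}
\end{equation}
It follows that \emph{a branch can end at a finite point only if $W$ is unbounded}. Indeed, if $W$ is bounded near this point, then $G$ is bounded and $K\leq C\sqrt W$, so $Q$ is bounded. Moreover $W'=\frac12-K+cK^2+WG$ is positive when $W$ is small. Thus $W$ is bounded below, $P$ and $\ln K$ are bounded, and the branch continues.

A dot will denote the derivative in the time $\tau=\int d\xi/W$. As long as $Q\geq0$ we have $W'\leq\frac52$, so the branch cannot end at a finite value of $\xi$ or of $\tau$. With
$$X=\xi/W,\qquad\Sigma=Q-\frac52+\frac X4,\qquad m=\frac{2+K-Q}{K^2},$$
we obtain from (\ref{ode}):
\begin{equation}
\begin{aligned}
&\dot K=-KQ/2,&&\dot Q=Q(2+K/2-Q)+W^2\Sigma,\\
&\dot X=1+X(Q-5/2),\qquad&&\dot m=-W^2\Sigma/K^2.
\end{aligned}
\label{dot}
\end{equation}

\subsubsection*{Invariant regions and behavior at infinity}
We say that a branch \emph{swells} if it enters $\{U<0,\,Q>2\}$. This region is forward invariant, since $U'=2-Q$, and $\dot Q=K-UW/2$ when $Q=2$.

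We say that it \emph{collapses} if it enters one of the regions
$$\{P<0,\;10W>\xi\}\quad\mbox{or}\quad\{P<0,\;K>1,\;E<0\},\qquad E=\frac{P(K-1)}2-\frac{10W-\xi}4.$$
Both are forward invariant. Indeed $K$ and $10W-\xi$ increase while $P<0$. In the first region $\dot P<0$ when $P=0$. In the second $\dot P=PW^2+E<0$, so that $E$ decreases.

The two behaviors exclude each other, and both are open conditions on the parameters.
\begin{lemme}
\label{sep}
A right branch which neither swells nor collapses is global. It satisfies $\xi^{-2}H\to a\in(0,\infty)$, $\xi U\to b\in\R$ and (\ref{symb}) as $\xi\to+\infty$.
\end{lemme}
\pf We have $U'\geq0$ wherever $U<0$, hence $U\geq\min(U_0,0)$. We have $Q\geq0$ and $W'\leq\frac52$ wherever $10W>\xi$, hence the branch is global. For large $\xi$ it follows that $Q\geq0$, so $K$ is bounded and $q=U'\leq2$. The momentum equation is:
\begin{equation}
q'=(W-P)q+\frac12(U-KP),\qquad P=\frac{2-q}W.
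\label{q}
\end{equation}
Let us show that $U$ is bounded. Either $U<0$ everywhere, or $U\geq0$ for large $\xi$. In the second case $q'\geq\xi q/4-C/\xi$ wherever $q\geq0$. If $q>8C\xi^{-2}$ at some large $\xi$, then $q$ grows without bound, which is impossible. Hence $U'\leq8C\xi^{-2}$, and $U$ is bounded in both cases.

Now $W=\xi/2+O(1)$ and $M'/M=5/(2W)$. Therefore $\xi^{-5}M$ and $\xi^{-2}H$ have finite positive limits. Also $P=O(1)$ by (\ref{mom}).

We use repeatedly the following fact. If $f'=Af+B$ with $A\sim\xi/2$ and $B=O(\xi^{-n})$, and if $f$ has polynomial growth, then
$$f(\xi)=-\int_\xi^\infty B(\xi')\exp\Big(-\int_\xi^{\xi'}A\Big)d\xi'=O(\xi^{-n-1}).$$
Applied to (\ref{q}), it gives $q=O(\xi^{-1})$, and then $q'=O(1)$ and $P,P'=O(\xi^{-1})$. Applied to the derivative of (\ref{q}), it gives $q'=O(\xi^{-2})$. Then (\ref{q}) reads $WU'+U/2=O(\xi^{-2})$, that is $(M^{1/5}U)'=O(\xi^{-2})$. So $\xi U$ converges and $U'=O(\xi^{-2})$.

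Assume finally that $U^{(i)}=O(\xi^{-1-i})$ for $i\leq j$, with $j\geq1$. Then $P^{(i)}=O(\xi^{-1-i})$ for $i<j$, $K^{(i)}=O(\xi^{-2-i})$ for $i\leq j$, and $P^{(j)}=-q^{(j)}/W+O(\xi^{-1-j})$. Differentiating (\ref{q}) $j-1$ times shows that $q^{(j)}$ has polynomial growth. One more differentiation gives $q^{(j+1)}=(W+o(1))q^{(j)}+O(\xi^{-1-j})$. Hence $U^{(j+1)}=O(\xi^{-2-j})$. The bounds on $H$ follow from $H'=HP/2$.\fin

\subsubsection*{Criteria for swelling and collapse}
\begin{lemme}
\label{swell}
A right branch which has a point where $X\geq\frac25$, $Q\geq\frac52$ and $K\geq3$ swells.
\end{lemme}
\pf Let $K_1\geq3$ be the value of $K$ at this point. There $m\leq m_1:=(K_1-\frac12)/K_1^2\leq\frac5{18}$. As long as $\Sigma>0$, the quantity $m$ decreases, so that $Q\geq2+K-m_1K^2$. This concave function is at least $\frac52$ on $[\frac35,K_1]$.

While $K$ decreases from $K_1$ to $\frac35$, we thus keep $Q\geq\frac52$, $X\geq\frac25$ and $\Sigma>0$. Moreover $\dot X\geq\frac25Q=-\frac45\dot K/K$. When $K=\frac35$ we therefore have $X\geq\frac25+\frac45\ln5>\frac53$.

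Next let $K$ decrease from $\frac35$ to $\frac15$, and suppose that $X\leq2$ throughout. As long as $\Sigma>0$ we have $Q\geq Q_*:=2+\frac56K$, with $Q_*\leq\frac52$. The ratio $\dot X/Q$ is increasing in $Q$ when $X>\frac25$, hence:
$$\frac{\dot X}Q\geq\frac{1-2(5/2-Q_*)}{Q_*}\geq\frac23K.$$
So $X$ increases, and $\Sigma\geq\frac16-\frac12+\frac5{12}>0$ persists. We get $\dot X\geq-\frac43\dot K$, and $X>\frac53+\frac8{15}>2$ when $K=\frac15$, a contradiction. Thus $X>2$, that is $U<0$, at a point where $Q>2$.\fin

\begin{lemme}
\label{bottom}
If $U_0=0$, $1<\kappa\leq2$ and $P_2\geq0$, the right branch swells.
\end{lemme}
\pf Set $k=K/K_0$, $b=K_0/2-3\in(0,\frac52]$ and $Y=P/W$. By (\ref{comp}), $Y_0=Y(0)$ satisfies $bY_0=\frac{12}5$. From (\ref{dot}):
$$\dot Y=b(Y-Y_0)+F,\qquad F=Y\big(Q-(3+b)(1-k)\big)+Q+\frac14\Big(X-\frac25\Big).$$
As long as $Q\geq0$ we have $X\geq\frac25$. Near $\xi=0$ we have $Q\sim\frac52P_1\xi^2$ and $1-k\sim\frac14P_1\xi^2$, so $F\sim F_2\xi^2$ with $F_2>0$. Thus $Y-Y_0\sim\frac25P_2\xi$ if $P_2>0$, and $Y-Y_0\sim F_2\xi^2/(5-b)$ if $P_2=0$. For small $\xi>0$ we conclude that:
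\begin{equation}
Y>Y_0,\qquad\frac52>Q>\frac{11}2(1-k)>0.
\label{boot}
\end{equation}
While (\ref{boot}) holds, $F>0$ and $Y$ increases. Since $\Sigma\geq-\frac{12}5(1-\frac25Q)$, we also have:
$$\frac{\dot Q}Q=2+(3+b)k-Q+\frac\Sigma Y\geq2+3k-Q+b\Big(\frac25Q-(1-k)\Big)\geq2+3k-Q.$$
So $(2+6k-Q)/k^2$ is nonincreasing, and $Q\geq(1-k)(2+8k)$. The right hand side exceeds $\frac52$ at $k=\frac35$. Therefore $k>\frac35$, $Q\geq\frac{34}5(1-k)$ and $\dot Q>Q$.

Consequently (\ref{boot}) ceases to hold at a finite time, at which $Q=\frac52$. There $K\geq\frac35K_0>3$, and Lemma \ref{swell} applies.\fin

\begin{lemme}
\label{top}
If $U_0=\frac{19}2$ and $1<\kappa<2$, the right branch collapses.
\end{lemme}
\pf Suppose not. Then $Q\geq0$ for $\xi\leq0$, so the branch exists on $[-19,0]$ and $K$ is nonincreasing there. In (\ref{mom}) we have $c\geq\frac{13}{121}$, hence $f:=K-cK^2\leq\frac1{4c}<2.33$. Initially $G=1.9$. As long as $G\geq1$:
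$$-\dot U=W(f-WG)\leq f_+^2/4<1.36.$$
Since $\frac d{d\tau}(\bar U-U)=-\frac52(\bar U-U)-\dot U$, this gives $\bar U-U<0.55$. Where $U$ decreases we have $Q>2$ and $-\dot K>K$. Hence $-\dot U\leq-f_+^2\dot K/(4K)$ everywhere, and:
$$U_0-U\leq\frac14\int_0^{1/c}K(1-cK)^2dK=\frac1{48c^2}<2.$$
Thus $G=\frac15U-\frac45(\bar U-U)>1.5-0.44>1$, and these bounds hold up to $\xi=0$. There $W=U>7.5$, and (\ref{mom}) gives $Q<4.33-7.5<0$. This is a contradiction.\fin

\subsubsection*{The shooting argument}
We use the parameters $(\kappa,U_0)\in[1+\e,2-\e]\times[0,\frac{19}2]$. They determine $P_1$ and $P_2$ by (\ref{comp}) with $\lambda=1$. Let $R_+$ and $R_-$ be the sets where the right branch swells and collapses, and define $L_\pm$ likewise for the left branch. The bottom side is in $R_+$ by Lemma \ref{bottom}, and the top side is in $R_-$ by Lemma \ref{top}.

\emph{The side $\kappa=1+\e$.} Here $P_1\to+\infty$ uniformly as $\e\to0$. We rescale the reflected left branch with $\lambda=P_1^{-1/2}$. Then $(\lambda,\kappa,p_0,p_1,p_2)\to(0,1,0,1,0)$ uniformly. For the limit solution $m$ is constant, so $Q=2+K-\frac29K^2$, and $Q>0$ for small $r>0$. Thus $K$ decreases from $6$ and reaches $\frac72$ at a finite value of $r$, where $Q>\frac52$ and $w<\frac52r$. The reflected branch has $\xi_0\geq0$, hence $X\geq r/w$. By Lemmas \ref{loc} and \ref{swell}, this side is in $L_+$ for small $\e$.

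\emph{The side $\kappa=2-\e$.} For $\kappa=2$ and $\lambda=1$, the bracket in (\ref{comp}) equals $\frac{198}5(1-P_0^2)$, and $0\leq P_0\leq\frac{19}{20}$. For small $\e$ we deduce that $P_1$ is bounded and:
$$P_0\leq40\e P_2\leq50P_0.$$
When $P_2$ is large, we rescale the reflected left branch with $\lambda=P_2^{-1/3}$. Lemma \ref{loc} gives $p=-r^2+O(r^3)+O(\lambda)$. At a fixed small $r>0$ we then have $p<0$, $K>1$ and $\lambda E=\frac12p(K-1)+O(\lambda)<0$. So there is $N$, independent of $\e$, such that the arc $P_0\geq40\e N$ is in $L_-$.

On the arc $P_0\leq40\e N$, the parameters approach the compact set $\{\kappa=2,\,P_0=0,\,0\leq P_2\leq50N\}$ as $\e\to0$. By Lemmas \ref{loc} and \ref{bottom}, this arc is in $R_+$ for small $\e$. We join it to the bottom side.

Lemma \ref{PM} now provides $\kappa\in(1,2)$ and $U_0\in(0,\frac{19}2)$ for which neither branch swells or collapses. Lemma \ref{sep} applies on both sides, and Theorem \ref{theo1} follows.\fin

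\section{Proof of Theorem \ref{theo2}}
\label{sec4}
\subsection{Formulation on a fixed cylinder}
\subsubsection*{Mass coordinate and weighted norms}
We describe the shape of the jet by an increasing function $z=Z(t,x)$, with $h=Z_x^{-1/2}$. In this coordinate $u=Z_t$, $v=Z_t+(h^2)_x$, and (\ref{jet}) becomes:
$$\mathcal E(Z):=v_t-h_x=Z_{tt}-(h^4Z_{xt}+h)_x=0.$$
For any profile, $(H^2W)'=\frac52H^2$ shows that $W$ has a single zero, so $M$ is defined as in Section \ref{sec3}. The profile gives the solution $Z_*=s^{1/2}M^{-1}(s^{-5/2}x)$, with radius $h_*$. Set:
$$d=s+(s^5+x^2)^{1/5},\qquad D^\beta=d^{\beta_1+\frac52\beta_2}\p_t^{\beta_1}\p_x^{\beta_2},\qquad[G]_k=\sum_{|\beta|\leq k}\sup|D^\beta G|.$$
We have $1\leq-\p_td\leq2$, and $d$ is comparable to $s(1+\xi^2)$. The functions $h_*/d$, $d/h_*$ and $d^{1/2}\p_tZ_*$ have finite norms $[\cdot]_k$ for all $k$. For the $x$ derivatives this is (\ref{symb}), and the equation expresses time derivatives through $x$ derivatives. In particular $Z_*$ is smooth up to $t=0$ for $x\neq0$.

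For $-1\leq t\leq0$, we extend $Z_*$ from $|x|\leq2$ to a function $\bar Z$ with $\bar Z_x>0$ and $\bar Z(t,x+8)=\bar Z(t,x)+L_1$, with no other singularity. We can arrange that $\mathcal E(\bar Z)$ vanishes to infinite order at $t=0$. Indeed the equation determines a formal power series in $t$ from $\bar Z$ and $\bar Z_t$ at $t=0$. This series is that of $Z_*$ for $0<|x|\leq2$. Borel's lemma gives a periodic correction, supported in $|x|\geq2$ and arbitrarily small in $C^1$, which realizes it. In $d$ we replace $x^2$ by a smooth $8$-periodic function, equal to $x^2$ for $|x|\leq2$ and positive for $2\leq|x|\leq4$.

Next we make the jet thin. For a small $\delta>0$ we replace $\bar Z$ and $d$ by
$$\delta^{1/2}\bar Z(t/\delta,x/\delta^{5/2})\qquad\mbox{and}\qquad\delta\,d(t/\delta,x/\delta^{5/2}),$$
keeping the same names. Neither function changes for $|x|\leq2\delta^{5/2}$. We now have $L=L_1\delta^{1/2}$ and $d\leq C\delta$.

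Let $\theta\in(0,\frac12)$ be given by Lemma \ref{inner} below. For periodic functions with values in a Hilbert space, set:
$$\|G\|_k^2=\sum_{|\beta|\leq k}\int_{-\delta}^0\int(d/\delta)^{-2\theta}|D^\beta G|^2\,d^{-7/2}dx\,dt.$$
We cover the domain, with bounded overlap, by boxes of size comparable to $d\times d^{5/2}$. Rescaling each box gives the usual interpolation and composition inequalities, as well as:
\begin{equation}
[(d/\delta)^{-\theta}G]_k\leq C_k\|G\|_{k+2},\qquad[c]_i\|G\|_{k-i}\leq C_k\big([c]_1\|G\|_{k-1}+[c]_k\|G\|_0\big)
\label{sob}
\end{equation}
for $1\leq i\leq k$. The constants do not depend on $\delta$. They remain uniform if all norms are restricted to $t<t_1$, with $t_1\in[-\delta/2,0)$.

Let $s_0=\sigma\delta$, with $\sigma$ small. \emph{All perturbations and source terms below vanish for $s\geq s_0$.} Unless stated otherwise, constants do not depend on $\delta$, $\sigma$ or $t_1$.

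\subsubsection*{The equation and an approximate solution}
Let $\B$ be the unit disc, with normalized measure $dy$ and average $\av{\cdot}$. We write $H^j$ for $H^j(\B)$, and all scalar functions of $y\in\B$ are radial. Set $\A f(y)=\int_0^1f(\sqrt\lambda y)d\lambda$. Then $\A f=\av f$ on $\p\B$, and $\A^{-1}f=f+\frac12y\cdot\nabla_yf$. Moreover $y\A f=2\nabla\Delta_{\rm Dir}^{-1}f$, so $y\A$ is bounded from $H^j$ to $H^{j+1}$.

The map $\Phi(t,x,y)=(Z,hy)$ is volume preserving, with image $\Omega(t)$. In these coordinates:
\begin{equation}
\nabla=(\p_z,\nabla_\perp)=(h^2\p_x-hh_x\,y\cdot\nabla_y,\;h^{-1}\nabla_y).
\label{grad}
\end{equation}
The axisymmetric divergence free fields without swirl are the images by $\Phi$ of the fields $(g,-\frac12y\A g_x)$, that is:
\begin{equation}
\V[g]=\Big(h^{-2}g,\;y\big(h_xg-\tfrac12h\A g_x\big)\Big),\qquad\V[g]\cdot(-h_z,y)=-\tfrac12h\av g_x\;\mbox{ on }\Gamma.
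\label{V}
\end{equation}
In particular $\p_t\Phi=\V[h^2Z_t]$. We look for a solution of the form:
$$Z=\bar Z+d^{1/2}\eta,\qquad\bu=\V[f],\qquad f=h^2Z_t+d^{5/2}\phi,\qquad\phi(t,x)\in H^2,\quad\av\phi=0.$$
The divergence and kinematic conditions then hold automatically. The acceleration is $\mathbf a=\p_t\bu+\V[d^{5/2}\phi]\cdot\nabla\bu$, where $\p_t$ is taken at fixed $(x,y)$. The other equations of (\ref{NS}) read $\F=0$ in weak form, where $\F(t,x)$ is the linear form on $H^1$ defined by:
\begin{equation}
\int d^{-7/2}\F(g)\,dx=\iint\big(\mathbf a\cdot\V[g]+2\nu\DD\bu:\DD\V[g]\big)dy\,dx-\int\varkappa\av g_x\,dx.
\label{weak}
\end{equation}

Let $\Y\simeq L^2\times\R$ be the space of the forms $g\mapsto\av{G_0g}+G_1\,g|_{\p\B}$. It contains $g\mapsto\av{G\cdot\nabla_yg}$ for $G\in H^1$. We identify a real number $\gamma$ with the form $\gamma\av\cdot$. The Neumann operator
$$(\mathsf N\phi)(g)=\nu(d/h)^6\big\langle(1+h_z^2|y|^2)^2\,\nabla_y\phi\cdot\nabla_yg\big\rangle$$
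is an isomorphism from $\{\phi\in H^2,\,\av\phi=0\}$ onto $\{F\in\Y,\,F(1)=0\}$.

We call \emph{coefficient} a smooth function of finitely many $D^\beta\eta$ and $D^\beta\phi$, and of fixed functions whose norms $[\cdot]_k$ are bounded uniformly in $\delta$. It may take its values in a space of functions of $y$, or in a space of bounded operators. The letter $c$ denotes any coefficient, and $O(d^a)$ means $d^ac$. For instance $h=O(d)$, $h_z=O(d^{1/2})$ and $f=O(d^{3/2})$.
\begin{lemme}
\label{struct}
We have $\F=\mathsf N\phi+\F_0+d\F_1$, where $\F_0,\F_1$ are coefficients with values in $\Y$. The term $\F_0$ does not depend on $\phi$, and $\F_0(1)=d^{7/2}h^{-2}\mathcal E(Z)$. The differentials of $\F_1$ with respect to the variables $D^\beta\phi$ are coefficients which map $H^1$ to $\Y$.
\end{lemme}
\pf By (\ref{grad}) and (\ref{V}), $\DD\V[g]=S\nabla_yg+Tg$, where $S\nabla_yg$ is the symmetric part of
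$$h^{-3}(1,h_zy)\otimes(-h_z\,y\cdot\nabla_yg,\nabla_yg).$$
The operator $T$ is of order two in $d^{5/2}\p_x$, with coefficients bounded on $L^2$ and on $H^1$. In the splitting $\R\times\R^2$, the diagonal blocks of $S$ and $T$ are $O(d^{-5/2})$. The off-diagonal blocks are $O(d^{-3})$ for $S$ and $O(d^{-2})$ for $T$.

The product of $S$ with $S$ in (\ref{weak}) gives $\mathsf N\phi$. The three other products have coefficients $O(d^{-5})$. After integration by parts in $x$, they map derivatives of $f$ in $H^1$ to $\Y$. Since $f=h^2Z_t+d^{5/2}\phi$, they have the announced form. The same is true for $\p_t\bu$, and for $\varkappa=1/h+O(1)$. The convective part of $\mathbf a$ is $O(d^{-1/2})$, which is smaller than $\p_t\bu$ by a factor $d$. It is covered by the product laws $H^2\cdot L^2\subset L^2$ and $H^1\cdot H^1\subset L^2$.

Finally take $g=h^2w(x)$. The diagonal blocks of $\DD\V[g]$ are $w_z$ and $-\frac12w_zI$. Up to terms smaller by a factor $d$, which we put in $\F_1$, the right hand side of (\ref{weak}) is:
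$$\int\big(Z_{tt}w+3\nu h^4Z_{xt}w_x-h^{-1}(h^2w)_x\big)dx=\int\mathcal E(Z)w\,dx.\eqno\Box$$

For $\eta=0$, let $\bar\phi$ solve $\mathsf N\bar\phi=\F_0(1)-\F_0$. Our unknown is $\U=(\eta,\phi-\bar\phi)$, with values in $\R\times H^2$. Then:
\begin{equation}
\F(0)=d^{7/2}\bar h^{-2}\mathcal E(\bar Z)+O(d).
\label{err}
\end{equation}
In the sequel $r$ is an integer which depends only on the profile. We increase it finitely many times, and it is fixed before Proposition \ref{prop2} is proved. If $\|\U\|_r\leq\e_0$ with $\e_0$ small, each coefficient below satisfies $[c]_1\leq C$ and $[c]_k\leq C_k(1+\|\U\|_{k+r})$.

\subsection{Uniform estimates for the linearized system}
\begin{proposition}
\label{prop1}
Let $\delta$ be small, let $\U$ and $F$ be smooth in $(t,x)$ for $t<0$, with $F$ valued in $\Y$, and let $\|\U\|_r\leq\e_0$. The equation $\F'(\U)\dot\U=F$ has a unique smooth solution $\dot\U=(\dot\eta,\dot\phi)$. With all norms restricted to $t<t_1<0$, and for $\delta\leq\delta(k)$:
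\begin{align}
\|\dot\U\|_k&\leq C_k\Big(\|F\|_{k+r}+(1+\|\U\|_{k+r})\big(\|F\|_r+\|\dot\U\|_r\big)\Big),\label{high}\\
\|\dot\U\|_0&\leq C\big(\|F\|_0+\|\dot\eta\|_r+\delta\|\dot\U\|_r\big).\label{low}
\end{align}
If $C_k$ is allowed to depend on $t_1$ and $\delta$, then (\ref{high}) holds for all $k$, without the term $\|\dot\U\|_r$.
\end{proposition}
The proof takes the next four paragraphs. A dot now denotes a variation, and $|\cdot|$ is the norm of $L^2(\B)$.

\subsubsection*{The good unknown}
Let $\zeta=\dot Z=d^{1/2}\dot\eta$ and $e=\dot h/h=-\frac12h^2\zeta_x$. We first allow $\dot\phi\in H^1$, and we set:
\begin{equation}
m=h^2\zeta,\qquad\psi=\dot f-2e\A^{-1}f=h^2\zeta_t+d^{5/2}(\dot\phi-2e\A^{-1}\phi)\in H^1.
\label{good}
\end{equation}
The average $\av{\A^{-1}\phi}$ is the boundary value $\phi_\Gamma$ of $\phi$. The condition $\av{\dot\phi}=0$ is thus equivalent to $\av\psi=h^2(\zeta_t+d^{5/2}\phi_\Gamma\zeta_x)$, which has the form:
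\begin{equation}
m_t+d^{5/2}\phi_\Gamma m_x=\av\psi+d^{-1}c\,m.
\label{L2}
\end{equation}
We introduce:
$$
\begin{aligned}
J_0g&=(d^{-3/2}g,\;d^{3/2}y\A g_x),\qquad Jm=(d^{-5/2}m,\;m_x,\;d^3m_{xx}),\\
J_1g&=(d^{-3/2}g,\;d\,g_x,\;d^{-2}\nabla_yg,\;d^4y\A g_{xx}).
\end{aligned}
$$
From (\ref{grad}) and (\ref{V}) we have:
$$d^{1/2}\V[g]=cJ_0g,\quad d\nabla\V[g]=cJ_1g,\quad J_0g=cJ_1g,\quad(e,d^3e_x)=cJm.$$
Solving successively for the components, we get conversely:
$$|J_0g|\leq Cd^{1/2}|\V[g]|,\qquad|J_1g|\leq C\big(d^{1/2}|\V[g]|+d|\nabla\V[g]|\big).$$

We claim that $\F'(\U)\dot\U=F$ is equivalent to (\ref{L2}) together with:
\begin{equation}
\begin{aligned}
&\iint\big(\V[\psi_t]\cdot\V[g]+2\nu\DD\V[\psi]:\DD\V[g]\big)dy\,dx-\int a\,m_{xxx}\av g_x\,dx=\int d^{-2}\av{R\cdot J_1g}dx,\\
&a=\tfrac12h^5(1+h_z^2)^{-3/2},\qquad R=cJ_0\psi+d^{1/2}cJ_1\psi+cJm+cF.
\end{aligned}
\label{L1}
\end{equation}
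To see this, we vary each factor in (\ref{weak}).

\emph{The velocity.} For fixed $g$, the variation of $\V[g]$ is:
$$\dot\V[g]=\Big(-2eh^{-2}g,\;y\big((he)_xg-\tfrac12he\A g_x\big)\Big).$$
In $\dot\bu=\V[\psi]+\V[2e\A^{-1}f]+\dot\V[f]$ the terms in $e_x$ cancel. We find $\dot\bu=\V[\psi]+e\mathbf b$, where:
$$\mathbf b=\Big(h^{-2}y\cdot\nabla_yf,\;y\big(3h_xf+h_x\,y\cdot\nabla_yf-hf_x-\tfrac12h\A f_x\big)\Big)=O(1)\;\mbox{ in }H^1.$$
Hence $d\nabla(e\mathbf b)=cJm$. By (\ref{grad}), the variation of $\nabla$ is $(cJm)\nabla$.

\emph{The acceleration.} By (\ref{L2}), $d\,e_t=cJ_1\psi+cJm$. By (\ref{good}):
\begin{equation}
d^{5/2}\dot\phi=\psi-\av\psi+2ed^{5/2}(\A^{-1}\phi-\phi_\Gamma).
\label{back}
\end{equation}
Poincar\'e's inequality then gives $\V[d^{5/2}\dot\phi]=cJ_1\psi+cJm$ in $H^1$. Moreover $\nabla\bu=O(d^{-1})$ in $H^1$, and $\V[d^{5/2}\phi]=O(d^{1/2})$ in $H^2$. The operator $\V[g]\cdot\nabla=g\p_x-\frac12y\A g_x\cdot\nabla_y$ does not depend on $Z$. Therefore:
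$$\dot{\mathbf a}=\V[\psi_t]+d^{-3/2}cJ_0\psi+d^{-1}(cJ_1\psi+cJm).$$

\emph{The test field.} The quantities $d^{1/2}\dot\V[g]$ and $d\nabla\dot\V[g]$ are bilinear in $Jm$ and $J_1g$, except for terms $c\,d\,e_xg$ and $c\,d^4e_{xx}g$. In these terms $g$ is not differentiated, and one integration by parts in $x$ gives them the required form.

\emph{The curvature.} Since $h_z=h^2h_x$ and $h_{zz}=h^2(h^2h_x)_x$, we have $\dot\varkappa=a\,m_{xxx}+d^{-1}cJm$. This proves (\ref{L1}).

\subsubsection*{Two inequalities on a thin jet}
We cut $\Omega(t)$ into slices of length between $h$ and $2h$. Since $h_z=O(d^{1/2})$, each slice is, after dilation, $O(\delta^{1/2})$ close in $C^4$ to a cylinder of unit radius.

On a cylinder, the antisymmetric gradient of an axisymmetric field without swirl has mean zero. We apply Korn's inequality there, absorb the error $O(\delta^{1/2})$ and sum over the slices. For all such fields this gives:
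\begin{equation}
\|\nabla\bw\|_{L^2(\Omega)}\leq C\|\DD\bw\|_{L^2(\Omega)}.
\label{korn}
\end{equation}

Next let $\Delta q=G$ in $\Omega$ and $q=0$ on $\Gamma$. For $p\in\R$ and $\delta\leq\delta(p)$ we have:
\begin{equation}
\sum_{j\leq3}\|d^{p+j-2}\nabla^jq\|_{L^2(\Omega)}\leq C_p\big(\|d^pG\|_{L^2(\Omega)}+\|d^{p+1}\nabla G\|_{L^2(\Omega)}\big).
\label{ell}
\end{equation}
For $j\leq1$, multiply the equation by $d^{2p-2}q$, and use $|q|\leq Cd|\nabla_\perp q|$ on each section and $|\nabla d|\leq Cd^{1/2}$. For $j=2,3$, apply the local elliptic estimate on each dilated slice.

\subsubsection*{Estimate of the high derivatives}
Let $(\psi,m)$ be a smooth solution of (\ref{L2}), (\ref{L1}). All integrals are restricted to $t<t_1$. Set:
$$
\begin{aligned}
&X_k=\|J_1\psi\|_k+\|Jm\|_k,\qquad I_k=\|J_0\psi\|_k,\\
&\Theta_k=X_{k-1}+\delta^{1/2}X_k+\|F\|_k+\|\U\|_{k+r}(X_1+\|F\|_0).
\end{aligned}
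$$
In this paragraph $C$ and $c_0>0$ do not depend on $k$. For $|\beta|=k$, let $\psi_\beta=\p^\beta\psi$, $m_\beta=\p^\beta m$ and:
$$\omega=\delta^\theta d^n,\qquad n=\beta_1+\tfrac52\beta_2-\tfrac34-\theta\geq k-2,\qquad\|G\|_\omega^2=\iint\omega^2d^{-2}|G|^2dx\,dt.$$
Put $A_\beta=\|J_1\psi_\beta\|_\omega$ and $B_\beta=\|Jm_\beta\|_\omega$. Then $X_k$ is equivalent to $X_{k-1}+\sum_{|\beta|=k}(A_\beta+B_\beta)$.

We differentiate (\ref{L1}). The pair $(\psi_\beta,m_\beta)$ solves the same equation with a source $R_\beta$, and (\ref{sob}) gives:
\begin{equation}
\|R_\beta\|_\omega\leq CB_\beta+C_k(I_k+\Theta_k).
\label{Rb}
\end{equation}
Indeed the commutators with the inertial and viscous terms contribute $I_k$ and $X_{k-1}$. The capillary term is $d^{-2}\av{d^{1/2}c\,D^{(0,1)}Jm\cdot J_1g}$ up to lower order, so its commutators contribute $\delta^{1/2}X_k$. The terms with many derivatives on the coefficients are bounded by $\Theta_k$.

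Let $\bv=\V[\psi_\beta]$. The field $\omega^2\bv$ is not divergence free, so we take as test field:
$$\V[g]=\omega^2\bv-\nabla q,\qquad\Delta q=\nabla\omega^2\cdot\bv,\qquad q|_\Gamma=0.$$
By (\ref{ell}) we have:
\begin{equation}
\sum_{j\leq3}\|\omega^{-1}d^{j-2}\nabla^jq\|_{L^2_{t,x,y}}\leq C_k(I_k+\delta^{1/2}X_k),\qquad\|J_1g\|_{1/\omega}\leq CA_\beta+C_k(I_k+\delta^{1/2}X_k).
\label{qb}
\end{equation}
We call \emph{remainder} any quantity bounded by $C_k(I_k+\Theta_k)X_k$. By (\ref{Rb}) and (\ref{qb}), the time integral of the right hand side of (\ref{L1}) is at most $CA_\beta B_\beta$ plus a remainder. We now bound the three terms on the left from below.

\emph{Inertia.} The field $\nabla q$ is orthogonal to $\V[\p_t\psi_\beta]$. This term is therefore $\frac12\int\omega^2|\bv|^2(t_1)dx\geq0$, up to a remainder.

\emph{Viscosity.} By (\ref{korn}) applied to $\omega\bv$, and by (\ref{qb}), this term is at least $c_0A_\beta^2$, up to a remainder.

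\emph{Capillarity.} This term equals $\iint\p_x^2m_\beta\,\p_x(a\av g_x)dx\,dt$. By (\ref{V}):
$$\av g_x=\omega^2\av{\psi_\beta}_x+2h^{-1}(-h_z,y)\cdot\nabla q|_\Gamma.$$
The part in $q$ is a remainder, by the trace inequality on $\B$ and (\ref{qb}). The part where $\p_x$ falls on $a\omega^2$ is bounded by $C_k\delta^{1/2}A_\beta B_\beta$. What is left is $S_2$, where:
$$S_j=\iint a_j\omega^2\,\p_x^jm_\beta\,\p_x^j\av{\psi_\beta}\,dx\,dt,\qquad a_0=d^{-6},\quad a_1=d^{-1},\quad a_2=a.$$
Clearly $|S_0|+|S_1|\leq CA_\beta B_\beta$. In $S_0+S_1+S_2$ we replace $\av\psi$ using (\ref{L2}) and integrate by parts. The essential point is that the weight decreases in time at a rate proportional to $k$:
$$-\p_t(a_j\omega^2)\geq(2n-C)\,d^{-1}a_j\omega^2.$$
The boundary terms at $t_1$ are nonnegative. The operator $d^{5/2}\phi_\Gamma\p_x$ is smaller than $\p_t$ by a factor $d$, so after integration by parts it gives a remainder. The term $d^{-1}cm$ gives at most $CB_\beta^2$ and a remainder. Hence $S_0+S_1+S_2\geq(c_0k-C)B_\beta^2$, up to a remainder.

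Collecting these bounds, we obtain:
$$c_0A_\beta^2+(c_0k-C)B_\beta^2\leq CA_\beta B_\beta+C_k(I_k+\Theta_k)X_k.$$
For $k$ larger than a fixed $k_*$, it follows that $X_k\leq C_k(I_k+\Theta_k)$.

It remains to estimate $I_k$. Since $d^{5/2}|J_0g_x|\leq|J_1g|$, the derivatives with $\beta_2\geq1$ are bounded by $C_kX_{k-1}$. For $\beta=(k,0)$, we test the equation for $\p_t^{k-1}\psi$ with $d^{-1}\omega^2\bv$, corrected by a gradient as above. The inertial term is exactly $\iint d^{-1}\omega^2|\bv|^2dx\,dt$. By (\ref{Rb}) at order $k-1$, (\ref{ell}) and the Cauchy-Schwarz inequality, all other terms are at most $C_k\Theta_kX_k$. Thus $I_k^2\leq C_k\Theta_kX_k$, and $X_k\leq C_k\Theta_k$.

We absorb $X_{k-1}$ by interpolation, and $\delta^{1/2}X_k$ by taking $\delta\leq\delta(k)$:
\begin{equation}
X_k\leq C_k\Big(\|F\|_k+(1+\|\U\|_{k+r})(X_1+\|F\|_0)\Big),\qquad k\geq k_*.
\label{Xk}
\end{equation}

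\subsubsection*{Existence and end of the proof of Proposition \ref{prop1}}
For fixed $t_1$ and $\delta$, the weight $d$ is bounded below. We repeat the computation, for any $k\geq0$, with $\omega=e^{-\mu t}$, $q=0$ and $g=\omega^2\psi_\beta$. The time derivatives now give the terms $\mu(\|J_0\psi_\beta\|_\omega^2+B_\beta^2)$, up to a positive factor.

The only top order error which is quadratic in $J_1\psi_\beta$ has the factor $C\delta^{1/2}$, with $C$ independent of $k$. All the others contain $J_0\psi$ or $Jm$, and are absorbed for $\mu$ large. By induction on $k$ we get $X_0\leq C\|F\|_0$, $X_1\leq C\|F\|_1$ and (\ref{Xk}) for all $k$, with constants depending on $t_1$ and $\delta$. This gives uniqueness.

For existence we use Galerkin's method in (\ref{L1}), with trigonometric polynomials in $x$ valued in finite dimensional subspaces of $H^1$, and we solve (\ref{L2}) exactly. The approximate problem is a linear Volterra system with a positive definite mass matrix. The Galerkin spaces are invariant under $\p_x$, so the test functions $e^{-2\mu t}\psi_\beta$ are allowed. The same estimates hold, and they give a smooth solution in the limit.

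By (\ref{good}) and (\ref{back}), $\dot\eta=cJm$, and $d\dot\phi=cJ_1\psi+cJm$ in $H^1$. By Lemma \ref{struct}:
$$\mathsf N\dot\phi=F+\sum_{|\beta|\leq r}\big(c\,D^\beta\dot\eta+c\,D^\beta(d\dot\phi)\big),$$
where the last coefficients map $H^1$ to $\Y$. Inverting $\mathsf N$ shows that $\dot\phi\in H^2$, and gives (\ref{low}). With (\ref{Xk}) and $X_1\leq C\|\dot\U\|_r$, it also gives (\ref{high}) and the last assertion, after increasing $r$.\fin

\subsection{Control of the unstable modes}
The term $\|\dot\U\|_r$ in (\ref{high}) will be controlled by the one-dimensional model. For $x\in\R$, with the original weight $d$, set:
$$\mathcal L\eta=d^{7/2}h_*^{-2}\mathcal E'(Z_*)(d^{1/2}\eta),\qquad|G|_{*,k}^2=\sum_{j\leq k}\iint\frac sd\,(d/\delta)^{-2\theta}|D^{(0,j)}G|^2d^{-7/2}dx\,dt.$$
\begin{lemme}
\label{inner}
There exist $k_1$ and $\theta\in(0,\frac12)$, a finite dimensional space $E$ of smooth functions supported in $\{s_0/2<s<s_0,\;|x|\leq Cs_0^{5/2}\}$, and a projection $\Lambda$ onto $E$, bounded for $|\cdot|_{*,k_1}$, with the following property. If $\mathcal L\eta=F$ and $\Lambda F=0$, then $|\eta|_{*,0}\leq C|F|_{*,k_1}$.
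\end{lemme}
\pf By scaling we may take $s_0=\delta=1$, and we write $h=h_*$. Let $\zeta=d^{1/2}\eta$. The variation of the effective velocity is $\dot v=\zeta_t-(h^4\zeta_x)_x$, and $\mathcal E'(Z_*)\zeta=\dot v_t+\frac12(h^3\zeta_x)_x$. By analogy with the effective pressure of Burtea and Haspot \cite{BH}, we set $\varrho=\dot v+\zeta/(2h)$. We obtain a heat equation coupled with an ordinary differential equation:
$$
\begin{cases}
\zeta_t=(h^4\zeta_x)_x+\varrho-\zeta/(2h),\\
\varrho_t=\varrho/(2h)+\frac12h^2h_x\zeta_x+O(d^{-2})\zeta+d^{-7/2}h^2F.
\end{cases}
$$
Take $F=0$, and let $e_j=d^{5j-11/2}|\p_x^j\zeta|^2$, $e_j'=d^{5j-7/2}|\p_x^j\varrho|^2$ and $N(t)=\sum_{j\leq k}\int(e_j+e_j')dx$.

In $dN/dt$, the diffusion gives $-c_0\int d^{-1}e_{k+1}$, and the decrease of the weight gives at most $-(5k-\frac72)\int d^{-1}e_k'$. The terms $\varrho/(2h)$ and $h^2h_x\zeta_x$ give, at top order, at most $\frac{c_0}2\int d^{-1}e_{k+1}+C\int d^{-1}e_k'$, with $C$ independent of $k$. Every other term has a factor of lower order, and is treated by interpolation. For a large $k=k_1$ we get:
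$$\frac{dN}{dt}\leq C\int d^{-1}(e_0+e_0')dx\leq\frac Ns+\frac Cs\int_{d\leq Cs}(e_0+e_0')dx.$$
By the usual variational theory, these estimates make the system well posed in the norm $N^{1/2}$.

Let $\mathcal X$ be the corresponding Hilbert space at $s=1$. Set $s=e^{-\tau}$ and $w(\tau)=(s^{-1/2}\zeta,s^{1/2}\varrho)(-s,s^{5/2}\,\cdot)$. By scale invariance $w$ evolves by a strongly continuous semigroup $S(\tau)$ on $\mathcal X$. Since $\|w\|_{\mathcal X}^2=s^2N$, we have for some $R$:
$$\|S(1)w\|_{\mathcal X}^2\leq e^{-1}\|w\|_{\mathcal X}^2+C\int_0^1\|S(\tau)w\|^2_{L^2(-R,R)}d\tau.$$
By Rellich's theorem, the last term tends to zero along weakly null sequences. The essential norm of $S(1)$ is thus at most $e^{-1/2}$. Outside the disc of this radius, its spectrum consists of isolated eigenvalues of finite multiplicity.

Choose $\theta\in(0,\frac12)$ such that no eigenvalue has modulus $e^{-\theta}$. Let $\Pi$ be the finite rank spectral projection for the eigenvalues of larger modulus. Then $e^{\theta\tau}S(\tau)(1-\Pi)$ decays exponentially as $\tau\to+\infty$, and $e^{\theta\tau}S(\tau)\Pi$ as $\tau\to-\infty$.

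A source $F$ becomes a source $\tilde F$ for $w$, with $\|e^{\theta\tau}\tilde F\|_{L^2(\mathcal X)}\leq C|F|_{*,k_1}$. We also have $|\eta|_{*,0}\leq C\|e^{\theta\tau}w\|_{L^2(\mathcal X)}$. Indeed these two $L^2(\mathcal X)$ norms carry the factors $(s/d)^{3-2\theta}$ and $(s/d)^{1-2\theta}$ in place of $s/d$. Set:
$$l(F)=\int_0^\infty S(-\tau)\Pi\tilde F(\tau)d\tau.$$
If $l(F)=0$, then $\Pi w(\tau)=-\int_\tau^\infty S(\tau-\tau')\Pi\tilde F(\tau')d\tau'$. Duhamel's formula for $(1-\Pi)w$ and Young's inequality give the desired estimate.

Any smooth compactly supported state $w_1$ can be reached at $s=\frac12$. It suffices to choose a smooth compactly supported $\eta$ which has this state and vanishes near $s=1$, and to take $F=1_{\{s>1/2\}}\mathcal L\eta$. Then $l(F)=S(-\ln2)\Pi w_1$. By density, $l$ maps $C_c^\infty(\{\frac12<s<1\})$ onto the finite dimensional space $\Pi\mathcal X$. We take a subspace $E$ on which $l$ is bijective, and $\Lambda=(l|_E)^{-1}l$.\fin

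By scaling, all our norms are equivalent on $E$, uniformly in $\delta$ and in small $\sigma$.
\begin{proposition}
\label{prop2}
Let $\e_0,\sigma,\delta$ be small and $\ell=3r$. Let $\U,F$ be as in Proposition \ref{prop1}, with $\|\U\|_\ell\leq\e_0$ and $\|F\|_\ell<\infty$. There exists $\gamma\in E$ such that the solution of $\F'(\U)\dot\U=F+\gamma$ satisfies, on the whole time interval and for $\delta\leq\delta(k)$:
\begin{equation}
\|\gamma\|_0+\|\dot\U\|_k\leq C_k\big(\|F\|_{k+\ell}+\|\U\|_{k+\ell}\|F\|_\ell\big).
\label{tame}
\end{equation}
\end{proposition}
\pf Fix $t_1\in(-s_0/2,0)$ and restrict the norms to $t<t_1$. Let $\chi(x)$ be a cut-off at scale $\delta^{5/2}$, equal to $1$ for $|x|\leq\delta^{5/2}$ and supported in $|x|<2\delta^{5/2}$. On this support $\bar Z=Z_*$. Where $\chi\neq1$ we have $s/d\leq C\sigma$.

We apply the equation to the test function $1$. Since $(\mathsf N\phi)(1)=0$, Lemma \ref{struct} gives:
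$$\mathcal L(\chi\dot\eta)=\gamma+\chi F(1)+G,\qquad|G|_{*,k_1}\leq C(\e_0+\delta+\sigma^{1/2})\|\dot\U\|_r.$$
The three small factors come from $Z-Z_*$, from $d\F_1$ and from $[\mathcal L,\chi]$. Suppose that $\gamma$ satisfies:
\begin{equation}
\Lambda\big(1_{\{t<t_1\}}\mathcal L(\chi\dot\eta)\big)=0.
\label{cond}
\end{equation}
Since $\Lambda\gamma=\gamma$, Lemma \ref{inner} gives:
\begin{equation}
\|\gamma\|_0+|\dot\eta|_{*,0}\leq C\|F\|_r+C(\e_0+\delta+\sigma^{1/2})\|\dot\U\|_r.
\label{a1}
\end{equation}

In each box of our covering, the set where $s/d$ is small is a thin strip in time. By the Sobolev and interpolation inequalities, it follows that $\|\dot\eta\|_r\leq\e\|\dot\eta\|_{2r}+C_\e|\dot\eta|_{*,0}$ for every $\e>0$. In (\ref{high}) with $k=2r$, we interpolate $\|\dot\U\|_r$ between $\|\dot\U\|_{2r}$ and $\|\dot\U\|_0$, and we use (\ref{low}). This yields:
$$\|\dot\U\|_{2r}\leq C\big(\|F\|_\ell+\|\gamma\|_0+|\dot\eta|_{*,0}\big).$$
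With (\ref{a1}), we get $\|\gamma\|_0+\|\dot\U\|_{2r}\leq C\|F\|_\ell$ for small $\e_0,\sigma,\delta$.

In particular $F=0$ forces $\gamma=0$. The condition (\ref{cond}) is a square linear system for $\gamma\in E$, so it has a solution for every $F$. This solution is bounded uniformly in $t_1$. We let $t_1\to0$ along a sequence for which it converges, and (\ref{tame}) follows from (\ref{high}).\fin

\subsection{Construction of the solution}
\subsubsection*{Convergence of the iteration}
Let $\chi_0(t)$ be a cut-off at scale $s_0$, equal to $1$ for $s\leq s_0/2$ and to $0$ for $s\geq s_0$. For $w=(\U,\gamma)$, with $\gamma\in E$ and $\|w\|_k=\|\U\|_k+\|\gamma\|_0$, we solve:
$$\mathcal P(w):=\F(\U)-(1-\chi_0)\F(0)-\gamma=0.$$
The error $\mathcal E(\bar Z)$ is flat at $t=0$, and is supported where $d$ is comparable to $\delta$. Since $\theta<1$, (\ref{err}) gives:
\begin{equation}
\|\mathcal P(0)\|_k\leq C_k\sigma+C_{k,\sigma}\delta.
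\label{P0}
\end{equation}
By Lemma \ref{struct} and (\ref{sob}), when $\|w\|_{2\ell},\|\dot w\|_{2\ell}\leq\e_0/2$ we have:
$$
\begin{aligned}
&\|\mathcal P(w)-\mathcal P(0)\|_k\leq C_k\|w\|_{k+\ell},\qquad\|\mathcal P'(w)\dot w\|_\ell\leq C\|\dot w\|_{2\ell},\\
&\|\mathcal P(w+\dot w)-\mathcal P(w)-\mathcal P'(w)\dot w\|_\ell\leq C\|\dot w\|_{2\ell}^2.
\end{aligned}
$$

Let $K=24\ell$. Choose a kernel in $C_c^\infty((0,1)^2)$ with integral $1$ and vanishing moments of orders $1,\dots,K$. We define $S_\lambda\U$ by cutting $\U$ with a partition of unity adapted to our boxes. Each piece is convolved in $(t,x)$ with this kernel, scaled to $\lambda^{-1}$ times the size of the box. The component $\gamma$ is left unchanged. The operator $S_\lambda$ uses only past values, so it preserves the vanishing for $s\geq s_0$. It satisfies:
$$\|S_\lambda w\|_k\leq C_k\lambda^{k-j}\|w\|_j\quad(j\leq k),\qquad\|(1-S_\lambda)w\|_{2\ell}\leq C\lambda^{2\ell-K}\|w\|_K.$$

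Starting from $w_0=0$, let $\dot w_n$ be the solution of $\mathcal P'(w_n)\dot w_n=\mathcal P(w_n)$ given by Proposition \ref{prop2}. Set $w_{n+1}=w_n-S_{\lambda_n}\dot w_n$ and $\lambda_{n+1}=\lambda_n^{3/2}$.

Put $p_n=\|\mathcal P(w_n)\|_\ell$ and $Y_n=1+\|w_n\|_{K+2\ell}$. Assume that $\|\mathcal P(0)\|_{K+\ell}\leq\lambda_0^{-10\ell}$. As long as $p_n\leq1$ and the smallness conditions hold, (\ref{tame}) gives $\|\dot w_n\|_0\leq Cp_n$ and $\|\dot w_n\|_K\leq CY_n$. Hence:
$$
\begin{aligned}
&\|w_{n+1}-w_n\|_{2\ell}\leq C\lambda_n^{2\ell}p_n,\qquad Y_{n+1}\leq C\lambda_n^{2\ell}Y_n,\\
&p_{n+1}\leq C\lambda_n^{4\ell}p_n^2+C\lambda_n^{-22\ell}Y_n.
\end{aligned}
$$
For $\lambda_0$ large, we obtain by induction $Y_n\leq\lambda_n^{6\ell}$, $p_n\leq\lambda_n^{-10\ell}$ and $\|w_n\|_{2\ell}\leq C\sum_j\lambda_j^{-8\ell}\leq\e_0/2$. The choice of $\lambda_0$ does not depend on $\sigma$ or $\delta$. By (\ref{P0}), the assumption on $\mathcal P(0)$ holds if we fix $\sigma$ small and then take any small $\delta$. Thus $w_n$ converges to a solution of $\mathcal P(w)=0$, with $\|w\|_{2\ell}\leq\e_0$.

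\subsubsection*{Regularity and behavior at the singular time}
Restrict the norms to $t<t_1<0$, and let $k$ be arbitrary. The last assertion of Proposition \ref{prop1} gives, as above:
$$1+\|w_{n+1}\|_{k+2\ell}\leq C_{k,t_1}\lambda_n^{2\ell}(1+\|w_n\|_{k+2\ell}).$$
Hence $\|w_{n+1}-w_n\|_k\leq C_{k,t_1}\lambda_n^{9\ell}$. Since $\|w_{n+1}-w_n\|_0\leq C\lambda_n^{-10\ell}$, the sequence converges by interpolation in all norms of order at most $k/2$. So $\U$ is smooth in $(t,x)$ for $t<0$.

For $s\leq T:=s_0/2$ we have $\chi_0=1$ and $\gamma=0$, hence $\F(\U)=0$. Averaging over rotations and reflections extends the weak formulation to all periodic divergence free test fields. We obtain in the usual way a periodic pressure for which (\ref{NS}) holds.

The surface and the trace of $\bu$ on it are smooth, because they are axisymmetric and smooth in $(t,x)$. Moreover $\bu$ is smooth in time with values in $H^2$ of the domain. The regularity theory of the Stokes system with Dirichlet data, on a domain depending smoothly on $t$, raises this exponent by one at each step. Thus $\bu$ and $p$ are $C^\infty$.

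Finally (\ref{sob}) gives, pointwise:
$$d^{-1/2}|Z-\bar Z|+d^{-1}|h-\bar h|\leq C\e_0(d/\delta)^\theta,\qquad d^{1/2}\sup_y|\bu-\bar Z_t\mathbf e_z|\leq C\big((d/\delta)^\theta+d^{1/2}\big).$$
Both $\bar h$ and $s+{\rm dist}(\bar Z,L\mathbb Z)^2$ are comparable to $d$, which proves (\ref{main1}). When $|z|\leq Rs^{1/2}$ and $s$ is small, we have $d\leq C_Rs$ and $\bar Z=Z_*$, which proves (\ref{main2}).\fin

\end{document}
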